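\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tr}{\operatorname{tr}}
\newenvironment{pf}{\noindent{\it Proof :} }{\hfill\qed\medskip}

\begin{document}
\title{Critical Riesz means and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed Riemannian manifold of dimension $n\geq 2$, which is even-dimensional or real-analytic, satisfies Riemann's localization principle for integrable functions at the critical index $(n-1)/2$ if and only if it is covered by a round real projective space. We also prove that on any compact Riemannian manifold the critical means of a generic integrable function diverge at every interior point.
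\end{abstract}

\section{Introduction}

The Bochner--Riesz means of order $\delta\geq 0$ of a function $f$ on a closed connected Riemannian manifold $M$ of dimension $n$ are the sums
$$S^\delta_\lambda f=\sum_{\lambda_j<\lambda}\Big(1-\frac{\lambda_j^2}{\lambda^2}\Big)^{\delta}\langle f,e_j\rangle\, e_j ,$$
where $(e_j)$ is a real orthonormal basis of eigenfunctions, $-\Delta e_j=\lambda_j^2e_j$. The order
$$\kappa=\frac{n-1}{2}$$
is the critical index. The simplest example is the circle, where the critical means are the partial sums of the Fourier series. We say that {\it localization holds at $x$} if $S^\kappa_\lambda f(x)\to 0$ for every $f\in L^1(M)$ which vanishes near $x$. On the circle this is Riemann's theorem.

In higher dimensions localization depends on the global geometry. Bochner \cite{Bo} showed in 1936 that it holds for Fourier integrals on $\R^n$ and fails on the torus $\mathbb{T}^n$, $n\geq2$. It fails on the sphere because of the antipodal point; see \cite{BC}, \cite{CT} for rank one symmetric spaces. Chen and Fan \cite{CF} showed that it fails, for a shifted version of the means, on simply connected compact semisimple groups of higher rank. On a general manifold, means of order $n-1$ do localize \cite{Ho}. As far as we know, the question of which manifolds behave like the circle at the critical index has been treated only in such symmetric examples.

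The answer turns out to be rigid. Call $M$ a {\it projective space form} if it has a Riemannian covering by a round $\RP^n$. Equivalently, $M$ has constant positive curvature and a fundamental group of even order. For even $n$ the only example is $\RP^n$. For odd $n$ there are others, such as lens spaces of even order and the Poincar\'e sphere.

\begin{thm}\label{loc}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$. Suppose that $n$ is even or that the metric is real-analytic. The following are equivalent:
\begin{enumerate}
\item[(i)] localization holds at every point;
\item[(ii)] localization holds at almost every point;
\item[(iii)] $M$ is a projective space form.
\end{enumerate}
The equivalence also holds for a smooth metric in odd dimension, provided that it has conjugate points or positive Liouville entropy.
\end{thm}

One case is thus left open: non-analytic metrics in odd dimension which have no conjugate points and zero Liouville entropy. The analogous statement for the spectral function $S^0_\lambda(x,y)$ has no exception. This function is $O(\lambda^\kappa)$ off the diagonal in $\R^n$, but not on a negatively curved closed manifold (\cite{JP}; see also \cite{LPS}).

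\begin{thm}\label{spec}
Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\geq2$. The following are equivalent:
\begin{enumerate}
\item[(i)] for every $r>0$, $S^0_\lambda(x,y)=O(\lambda^\kappa)$ uniformly for $d(x,y)>r$;
\item[(ii)] for almost every $x$ and every $r>0$, the same bound holds uniformly in the points $y$ with $d(x,y)>r$;
\item[(iii)] $M$ is a projective space form.
\end{enumerate}
\end{thm}

The other classical $L^1$ phenomenon is Kolmogorov's everywhere divergent Fourier series \cite{Ko}. Almost everywhere divergence at the critical index was proved by Stein \cite{St} for tori, by Chen and Fan \cite{CF} for compact semisimple groups, and by Chen, Fan and Zhang \cite{CFZ} for spheres. The recent papers \cite{Zh}, \cite{CFLL} determine the orders which give almost everywhere convergence on all closed manifolds at once; for $L^1$ the sharpness is shown on specially constructed metrics. Our last theorem shows that Kolmogorov's phenomenon, in its everywhere form, occurs for every metric.

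\begin{thm}\label{div}
Let $M$ be a smooth compact Riemannian manifold of dimension $n\geq2$, either closed or with smooth boundary and Dirichlet or Neumann conditions. The functions $f$ such that
$$\limsup_{\lambda\to\infty}|S^\kappa_\lambda f(x)|=\infty\quad\text{at every interior point }x$$
form a dense $G_\delta$ subset of $L^1(M)$.
\end{thm}

The proofs rest on Kronecker's theorem, whose use in this subject goes back to \cite{Bo}. Aligning the contributions of geodesics to a smoothed spectral function is a technique of \cite{JP}. Point masses with rationally independent distances were used in \cite{St}, \cite{Ka}, \cite{CF}, \cite{CFZ}. On the geometric side we use the solution of Blaschke's Wiedersehen conjecture, a determinant inequality of Berger and Kazdan \cite{BK}, and an average over the unit tangent bundle in the spirit of \cite{Cr}.

Let us describe the argument for Theorem \ref{loc}. Localization at $x$ bounds a family of trigonometric polynomials in $\lambda$, whose frequencies are the lengths of the geodesics from $x$ to a point $y$. A coefficient blows up when $y$ approaches a conjugate point, so the only possible conjugate point of $x$ is $x$ itself. If there are conjugate points, this forces $M$ to be a projective space form. If there are none, we align all the phases, and the sum of the coefficients must be bounded. But Jacobi fields then grow at least at the Euclidean rate on a set of definite measure, and this makes the sum diverge.

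Section 2 contains the notation, and Section 3 treats projective space forms. The trigonometric polynomials are constructed in Section 4. Sections 5 and 6 deal with manifolds with and without conjugate points. Section 7 gives two results on the rational independence of lengths, and the theorems are proved in Section 8.

\tableofcontents

\section{Terminology}

Until Section \ref{last}, $M$ is smooth, closed and connected, and $n\geq2$.

\subsection{Riesz kernels}

We write $S^\delta_\lambda(x,y)$ for the kernel of $S^\delta_\lambda$, and we put
$$R^\delta_\lambda(x,y)=\sum_{\lambda_j<\lambda}(\lambda-\lambda_j)^\delta e_j(x)e_j(y),\qquad\lambda\in\R .$$
Thus $R^0_\lambda=S^0_\lambda$. Both kernels act on finite measures. The following comparison is taken from \cite[(2.1), (4.2)]{Zh}.

\begin{lem}\label{compare}
For any finite measure $\mu$ and any point $x$,
$$\sup_{\lambda>0}\lambda^{-\delta}|R^\delta_\lambda\mu(x)|\leq\sup_{\lambda>0}|S^\delta_\lambda\mu(x)|.$$
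\end{lem}

\begin{pf}
The Taylor coefficients $d_i$ of
$$(1+\sqrt{1-z})^{-\delta}=2^{-\delta}\Big(1-\frac{1-\sqrt{1-z}}2\Big)^{-\delta}$$
are nonnegative and their sum is $1$. Taking $z=1-s^2$ gives $(1-s)^\delta=\sum_i d_i(1-s^2)^{\delta+i}$ for $0\leq s<1$. Hence $\lambda^{-\delta}R^\delta_\lambda=\sum_i d_iS^{\delta+i}_\lambda$. For $i\geq1$, the beta integral shows that $S^{\delta+i}_\lambda$ is the average of the $S^\delta_{\lambda\sqrt t}$, $0<t<1$, for the weight $t^\delta(1-t)^{i-1}$.
\end{pf}

We say that a point $x$ is {\it $\delta$-bounded} if for every $r>0$
$$\sup_{\lambda\geq1}\ \sup_{d(x,y)>r}\lambda^{-\kappa}|R^\delta_\lambda(x,y)|<\infty .$$
Condition (ii) of Theorem \ref{spec} says that almost every point is $0$-bounded.

\begin{lem}\label{banach}
If localization holds at $x$, then $x$ is $\kappa$-bounded.
\end{lem}

\begin{pf}
The linear forms $f\mapsto S^\kappa_\lambda f(x)$, $\lambda>0$, are pointwise bounded on $L^1(\{y:d(x,y)>r\})$. By the Banach--Steinhaus theorem their norms $\sup_{d(x,y)>r}|S^\kappa_\lambda(x,y)|$ are bounded. Now apply Lemma \ref{compare} to Dirac masses.
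\end{pf}

\subsection{Geodesics and Jacobians}

Let $SM$ be the unit tangent bundle, $g^t$ the geodesic flow, and $\gamma_v$ the geodesic with initial velocity $v$. We give the spheres $S_xM$ and the bundle $SM$ their natural probability measures; the one on $SM$ is invariant under $g^t$.

In a parallel orthonormal frame of $\dot\gamma_v^\perp$, let $A_v(t)$ be the matrix solution of the Jacobi equation with $A_v(0)=0$ and $A_v'(0)=I$. Put
$$J(v,t)=|\det A_v(t)|.$$
Its positive zeros are the {\it conjugate times} of $v$, and they are isolated. If $\gamma$ is the restriction of $\gamma_v$ to $[0,L]$, we write $L_\gamma=L$ and $J_\gamma=J(v,L)$, and we let $m_\gamma$ be its Morse index.

The symbol $\sum_\gamma$ denotes a sum over the geodesics of positive length from $x$ to $y$. The area formula for $\exp_x$ gives, for $F\geq0$,
\begin{equation}\label{area}
\int_M\sum_\gamma F(\gamma)\,dy=|\Sp^{n-1}|\int_{S_xM}\int_0^\infty F\big(\gamma_v|_{[0,t]}\big)\,J(v,t)\,dt\,dv .
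\end{equation}

A closed manifold is a {\it Wiedersehen manifold} if, for some $\ell>0$, the cut locus of every point is a single point at distance $\ell$. We will use the theorem that {\it a Wiedersehen manifold is isometric to a round sphere}. It is due to Green \cite{Gr} for $n=2$, and to Berger, Kazdan, Weinstein and Yang in general (\cite[Appendices D and E]{Be}, \cite{BK}, \cite{We}, \cite{Ya}).

\section{Projective space forms}

We begin with the positive examples. The computation is of a classical kind; compare \cite{BC}.

\begin{prop}\label{forms}
Let $M$ be a projective space form, $\delta\in\{0,\kappa\}$ and $r>0$. Then
$$|S^\delta_\lambda(x,y)|\leq C_r\lambda^{\kappa-\delta}\qquad\text{for }\lambda\geq1,\ d(x,y)>r .$$
Moreover localization holds at every point.
\end{prop}

\begin{pf}
After scaling, $M=\Sp^n/\Gamma$ with $-I\in\Gamma$. The projector for the eigenvalue $k(k+2\kappa)$ has kernel $\sum_{\sigma\in\Gamma}Z_k(x\cdot\sigma y)$, where $Z_k=c_n(k+\kappa)C^\kappa_k$ and $C_k^\kappa$ is the Gegenbauer polynomial. Since $-I\in\Gamma$, this kernel vanishes for odd $k$. For the same reason, if $d(x,y)>r$, the angle $\vartheta$ between $x$ and any $\sigma y$ lies in $[r,\pi-r]$.

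On this interval, Darboux's expansion \cite[\S8.21]{Sz} writes $Z_k(\cos\vartheta)$ as a finite combination, with bounded coefficients, of terms $(k+1)^\alpha e^{\pm ik\vartheta}$ with $\alpha\leq\kappa$. The error is $O((k+1)^{-2})$, which is summable.

Put $K=\sqrt{\lambda^2+\kappa^2}-\kappa$, which is comparable to $\lambda$. We have $\lambda^2-k(k+2\kappa)=(K-k)(K+2\kappa+k)$. So it remains to bound $\sum_mF(2m)z^m$, where $z=e^{\pm2i\vartheta}$ and
$$F(s)=\lambda^{-2\delta}(K-s)^\delta(K+2\kappa+s)^\delta(s+1)^\alpha\quad\text{on }[0,K),$$
with $F=0$ elsewhere. Fix an integer $N>\kappa+1$. On $[0,K)$,
$$|F^{(N)}(s)|\leq C(s+1)^{\kappa-N}+C\lambda^{\kappa-\delta}(K-s)^{\delta-N},$$
as one sees by treating $s\leq K/2$ and $s\geq K/2$ separately. Also $|F|\leq C\lambda^{\kappa-\delta}$ within distance $2N+1$ of $0$ and of $K$. Hence the $N$-th differences of the sequence $F(2m)$ have $\ell^1$ norm at most $C\lambda^{\kappa-\delta}$. Since $|1-z|\geq2\sin r$, multiplying the sum by $(1-z)^N$ gives the estimate.

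Finally, let $f\in L^1$ vanish on the ball $B(x,2r)$. Approximate it in $L^1$ by smooth functions $h$ which vanish on the closed ball $\bar B(x,r)$. We have $S^\kappa_\lambda h(x)\to0$, so
$$\limsup_{\lambda\to\infty}|S^\kappa_\lambda f(x)|\leq C_r\|f-h\|_1 ,$$
which is arbitrarily small.
\end{pf}

\section{Riesz means and sums over geodesics}

\subsection{The wave kernel}

Put $\hat\psi(t)=\int\psi(u)e^{-iut}du$ and $P=\sqrt{-\Delta}$. We use the standard leading term of the wave kernel at non-conjugate points.

\begin{lem}\label{wave}
Let $\hat\psi$ be smooth, with support in $[-T,T]\setminus\{0\}$. Suppose that $y$ is not conjugate to $x$ along any geodesic of length at most $T$. Then, as $\lambda\to+\infty$, the sum $\sum_j\psi(\lambda-\lambda_j)e_j(x)e_j(y)$ equals
$$\frac{\lambda^\kappa}{(2\pi)^{\kappa+1}}\sum_\gamma J_\gamma^{-1/2}\sum_\pm\hat\psi(\pm L_\gamma)\,e^{\pm i\left(\lambda L_\gamma-(\kappa+m_\gamma)\pi/2\right)}+O(\lambda^{\kappa-1}).$$
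\end{lem}

This is the Van Vleck formula for the Fourier integral operator $e^{-itP}$; see \cite[\S1]{DG} and \cite[Chapter 3]{SV}, and \cite[\S3.3]{LPS} for the normalization. Only finitely many geodesics contribute. Near each of them the kernel of $e^{-itP}$ is conormal to $t=\pm L_\gamma(x,y)$, and the invariance of its principal symbol under the flow gives the factor $J_\gamma^{-1/2}$. When there are no conjugate points, the formula also follows from the Hadamard parametrix on the universal cover (\cite{Ber}, \cite{JP}). The value of $m_\gamma$ will matter to us only in that case, where it is $0$.

\subsection{Bounded trigonometric polynomials}

Fix a smooth even function $\beta$ which is nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Given $\delta\geq0$, put
$$a_\gamma=J_\gamma^{-1/2}L_\gamma^{-\delta-1},\qquad\theta=(\kappa+\delta+1)\frac\pi2 .$$
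At the critical index, $\theta=n\pi/2$. For $0<\epsilon<T$ let $\chi(t)=\beta(t/T)-\beta(t/\epsilon)\geq0$, and
$$G(\lambda;x,y)=\sum_\gamma\chi(L_\gamma)\,a_\gamma\cos\Big(\lambda L_\gamma-\theta-m_\gamma\frac\pi2\Big).$$

\begin{prop}\label{transfer}
Let $\mu$ be a measure with finite support, no point of which is conjugate to $x$ along a geodesic of length at most $T$. Then
$$\sup_{\lambda\in\R}\Big|\int G(\lambda;x,y)\,d\mu(y)\Big|\leq C\limsup_{\lambda\to\infty}\lambda^{-\kappa}|R^\delta_\lambda\mu(x)|,$$
where $C$ depends only on $n$, $\delta$ and $\beta$.
\end{prop}

\begin{pf}
Let $B$ be the upper limit on the right, which we may suppose finite. Define $\rho$ by $\hat\rho=\chi$. By dilation invariance, $\|\rho\|_1\leq C_\beta$ independently of $\epsilon$ and $T$. The function $\psi=\rho*u_+^\delta$ has Fourier transform
$$\hat\psi(t)=\Gamma(\delta+1)\,\chi(t)\,|t|^{-\delta-1}e^{-i\,\mathrm{sgn}(t)(\delta+1)\pi/2},$$
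which is smooth because $\chi$ vanishes near $0$. Moreover
$$\int\rho(u)R^\delta_{\lambda-u}(x,y)\,du=\sum_j\psi(\lambda-\lambda_j)e_j(x)e_j(y).$$
So Lemma \ref{wave} gives
$$\lambda^{-\kappa}\int\rho(u)R^\delta_{\lambda-u}\mu(x)\,du=\frac{2\Gamma(\delta+1)}{(2\pi)^{\kappa+1}}\int G(\lambda;x,y)\,d\mu(y)+o(1).$$
Since $\rho$ decays rapidly, the upper limit of the modulus of the left side is at most $C_\beta B$. The integral on the right is a trigonometric polynomial in $\lambda$. It is almost periodic, so the supremum of its modulus equals the upper limit at $+\infty$.
\end{pf}

\begin{cor}\label{bound}
Let $x$ be $\delta$-bounded and let $r>0$. There is $B>0$ such that
\begin{equation}\label{key}
\Big|\sum_\gamma\beta(L_\gamma/T)\,a_\gamma\cos\Big(\lambda L_\gamma-\theta-m_\gamma\frac\pi2\Big)\Big|\leq B
\end{equation}
for all $\lambda\in\R$, all $T>0$, and all $y$ with $d(x,y)>r$ which are not conjugate to $x$ along a geodesic of length at most $T$.
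\end{cor}

\begin{pf}
All the lengths exceed $r$, so the sum vanishes if $T\leq r$. If $T>r$, it equals $G$ for $\epsilon=r$, and we take for $\mu$ the Dirac mass at $y$.
\end{pf}

\section{Manifolds with conjugate points}

\subsection{Conjugate points of a bounded point}

\begin{lem}\label{critical}
If $x$ is $\delta$-bounded, then $\exp_x$ has no critical value other than $x$.
\end{lem}

\begin{pf}
Suppose that $w_0$ is a critical point and that $y_0=\exp_xw_0\neq x$. Take $r=d(x,y_0)/2$, $T=2|w_0|+2$, and $B$ as in Corollary \ref{bound}. On a small neighbourhood $W$ of $w_0$, the vectors $w=tv$ satisfy
$$t<T/2,\qquad d(x,\exp_xw)>r,\qquad J(v,t)^{1/2}\,t^{\delta+1}<\frac1{3B}.$$
Conjugate times are isolated, so $W$ contains a regular point. Hence $\exp_x$ maps some open subset of $W$ diffeomorphically onto an open set $V$. By Sard's theorem, $V$ contains a regular value of $\exp_x$.

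For $y$ near this value, the geodesics from $x$ to $y$ of length at most $T$ are among finitely many distinct geodesics $\gamma_1(y),\dots,\gamma_k(y)$. These depend smoothly on $y$ and have non-conjugate endpoints. We number them so that $\gamma_1(y)$ comes from $W$.

The gradient of $L_{\gamma_i(y)}$ is the final velocity of $\gamma_i(y)$. If two lengths agreed on an open set, the two geodesics would have the same length and the same final velocity, so they would coincide. We can therefore choose $y$ such that $L_{\gamma_1}\neq L_{\gamma_i}$ for all $i\geq2$.

For this $y$, the coefficient of $e^{i\lambda L_{\gamma_1}}$ in the sum \eqref{key} has modulus $a_{\gamma_1}/2>3B/2$. This is impossible for a trigonometric polynomial bounded by $B$.
\end{pf}

\subsection{The universal cover is a Wiedersehen manifold}

\begin{prop}\label{rigid}
Suppose that $M$ has conjugate points and that, for some $\delta\geq0$, the $\delta$-bounded points are dense. Then $M$ is a projective space form.
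\end{prop}

\begin{pf}
We proceed in four steps. The third is a classical argument; compare \cite[Chapter 5]{Be}.

\medskip
\noindent{\bf 1. Every conjugate point is the starting point.}
Let $t$ be a conjugate time of $v$. The Morse index of a segment jumps at $t$, and it is locally constant at non-conjugate lengths. So every $v'$ close to $v$ has a conjugate time close to $t$. Take $v'$ based at a $\delta$-bounded point, apply Lemma \ref{critical}, and let $v'\to v$. We get $\gamma_v(t)=\gamma_v(0)$.

The same persistence shows that the first conjugate time $\tau:SM\to(0,\infty]$ is upper semicontinuous. It is also lower semicontinuous, since $J$ is continuous and there is no conjugate time below the injectivity radius. So $\tau$ is continuous.

\medskip
\noindent{\bf 2. The function $\tau$ is constant on each sphere $S_xM$.}
Let $v\in S_xM$ with $\tau(v)<\infty$, and let $v'\in S_xM$ tend to $v$. Put $w=\tau(v)v$ and $w'=\tau(v')v'$. Then $w'\to w$ and $\exp_xw'=\exp_xw$. Hence
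$$d_w\exp_x(w'-w)=O(|w'-w|^2).$$
By the Gauss lemma, $\langle w'-w,v\rangle=O(|w'-w|^2)$. The left side equals $\tau(v')-\tau(v)+O(|v'-v|^2)$, and therefore
$$\tau(v')-\tau(v)=O(|v'-v|^2).$$
So $\tau|_{S_xM}$ has zero differential wherever it is finite. Its finite level sets are then open and closed in the connected sphere $S_xM$. We write $\ell(x)\in(0,\infty]$ for its constant value.

\medskip
\noindent{\bf 3. Cut loci in the universal cover $\tilde M$ are points.}
Let $p\in\tilde M$ lie over a point $x$ with $\ell=\ell(x)<\infty$. By Step 1, $\exp_p$ maps the sphere of radius $\ell$ into the fibre over $x$, hence to a single point $p'$. No geodesic from $p$ minimizes beyond $\ell$. So $\tilde M$ is compact and is the image of the closed ball $\bar B_\ell\subset T_p\tilde M$.

The induced map $\bar B_\ell/\partial B_\ell\to\tilde M$ is a local diffeomorphism on the open ball. It is also a local homeomorphism at the collapsed point. Indeed $\Phi(v)=-\dot\gamma_v(\ell)$ is a continuous injection from $S_p\tilde M$ to $S_{p'}\tilde M$, hence a homeomorphism, and
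$$\exp_p((\ell-s)v)=\exp_{p'}(s\Phi(v)).$$
The induced map is thus a covering, and so a homeomorphism. It follows that all geodesics from $p$ minimize exactly up to time $\ell$, and that the cut locus of $p$ is $\{p'\}$.

Since $\tilde M$ is compact, no exponential map can be a covering of $\tilde M$ by $\R^n$. So $\ell$ is finite everywhere, and the above applies to every $p$.

\medskip
\noindent{\bf 4. The function $\ell$ is constant.}
The map $\sigma:p\mapsto p'$ is continuous and covers the identity of $M$. It is therefore a deck transformation, and in particular an isometry. Let $p,q\in\tilde M$. The point $q$ lies on a minimizing geodesic from $p$ to $\sigma p$, so
$$\ell(q)=d(q,\sigma q)\leq d(q,\sigma p)+d(\sigma p,\sigma q)=d(q,\sigma p)+d(p,q)=\ell(p).$$
By symmetry $\ell$ is constant.

Thus $\tilde M$ is a Wiedersehen manifold, hence a round sphere, and the deck transformation $\sigma$ is its antipodal map.
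\end{pf}

\section{Manifolds without conjugate points}

In this section $M$ has no conjugate points. We write $|\cdot|$ for Lebesgue measure on the line.

\subsection{Growth of the Jacobian}

\begin{lem}\label{growth}
For every $T>0$,
$$\int_{SM}\big|\{t\in[T,3T]:J(v,t)\geq(T/2)^{n-1}\}\big|\,dv\ \geq\ \frac T4 .$$
\end{lem}

\begin{pf}
Fix $v$ and write $A=A_v$. For $0<s<t$, the matrix solution of the Jacobi equation which vanishes at $s$ with derivative $I$ is
$$A(t)\Big(\int_s^t(A^{\top}A)^{-1}du\Big)A(s)^{\top}.$$
Let $h$ be a primitive of $J(v,\cdot)^{-2/(n-1)}$ on $(0,\infty)$. As in \cite{BK}, Minkowski's determinant inequality gives
$$\Big(\det\int_s^t(A^{\top}A)^{-1}du\Big)^{1/(n-1)}\geq h(t)-h(s).$$
Therefore
\begin{equation}\label{mink}
J(g^sv,t-s)^{-2/(n-1)}\leq\frac{h'(s)h'(t)}{(h(t)-h(s))^2}.
\end{equation}

Let $I_k=[kT,(k+1)T]$, and let $p_k$ be the increment of $h$ on $I_k$. The integral of the right side of \eqref{mink} over $I_1\times I_3$ is
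$$\log\Big(1+\frac{p_1p_3}{p_2(p_1+p_2+p_3)}\Big)\leq\log\Big(1+\frac{p_3}{p_2}\Big).$$
Its integral over $I_2\times I_4$ is
$$\log\Big(1+\frac{p_2p_4}{p_3(p_2+p_3+p_4)}\Big)\leq\log\Big(1+\frac{p_2}{p_3}\Big).$$
One of the two integrals is at most $\log2$. By Chebyshev's inequality, the left side of \eqref{mink} is at most $4/T^2$ on at least half of the corresponding square. On both squares, $s$ and $u=t-s$ lie in $[T,3T]$. So for every $v$ the set
$$\{(s,u)\in[T,3T]^2:J(g^sv,u)\geq(T/2)^{n-1}\}$$
has area at least $T^2/2$. Integrate in $v$, use the invariance of the measure under $g^s$, and divide by $2T$.
\end{pf}

\subsection{The sum of the coefficients}

A geodesic is minimizing on time intervals shorter than the injectivity radius. During such an interval it spends time at most $2r$ in a closed ball of radius $r$. We can therefore fix $r>0$ such that
\begin{equation}\label{time}
\big|\{t\in[T,3T]:d(x,\gamma_v(t))\leq r\}\big|\leq\frac T{16}
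\end{equation}
for all $x\in M$, $v\in S_xM$ and $T\geq1$.

\begin{cor}\label{mass}
Let $\delta\geq0$. There are $c>0$ and a set $E\subset M$ of positive measure such that each $x\in E$ satisfies
\begin{equation}\label{block}
\int_{d(x,y)>r}\ \sum_{\gamma:\,T\leq L_\gamma<3T}a_\gamma\ dy\ \geq\ c\,T^{\kappa-\delta}
\end{equation}
for infinitely many $T$ of the form $3^k$, $k\in\mathbb{N}$.
\end{cor}

\begin{pf}
Let $q_T(x)$ be the average over $S_xM$ of the integrand in Lemma \ref{growth}, divided by $T$. Then $0\leq q_T\leq2$, and the mean of $q_T$ over $M$ is at least $1/4$. So $\{q_T\geq1/8\}$ has at least $1/16$ of the volume of $M$. The same is true of the set $E$ of points which satisfy $q_{3^k}(x)\geq1/8$ for infinitely many $k$.

Suppose that $q_T(x)\geq1/8$. By \eqref{area} and \eqref{time}, the left side of \eqref{block} is at least
$$|\Sp^{n-1}|\Big(\frac T8-\frac T{16}\Big)\Big(\frac T2\Big)^{\kappa}(3T)^{-\delta-1}.$$
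This is the required bound.
\end{pf}

\section{$\Q$-linear independence of lengths}

\subsection{All the geodesics between two points}

The first lemma is Bochner's argument for the torus.

\begin{lem}\label{analytic}
Let $M$ be real-analytic and without conjugate points, and let $x\in M$. For almost every $y$, the lengths of the geodesics from $x$ to $y$ are linearly independent over $\Q$.
\end{lem}

\begin{pf}
These lengths are the numbers $d(p,\tilde y)$, where $\tilde y\in\tilde M$ is a lift of $y$ and $p$ runs over the lifts of $x$. Since $\exp_p$ is an analytic diffeomorphism, $d(p,\cdot)$ is analytic except at $p$, where it is not differentiable.

A finite combination $\sum k_id(p_i,\cdot)$, with distinct $p_i$ and nonzero integers $k_i$, is therefore not identically zero. It is analytic on the connected set $\tilde M\setminus\{p_i\}$, so its zero set has measure zero. There are only countably many such combinations.
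\end{pf}

\subsection{Short geodesics from an arbitrary point}

For Theorem \ref{div} we need independence at every point $x$, and for smooth metrics. We get it at the cost of $n$ relations.

\begin{lem}\label{rank}
Let $\iota>0$ be less than the injectivity radius. Almost every $(y_1,\dots,y_N)\in M^N$ has the following property. For every $x\in M$ and every set $I$ of indices such that $0<d(x,y_j)<\iota$ for $j\in I$, the numbers $d(x,y_j)$, $j\in I$, span a $\Q$-vector space of dimension at least $\#I-n$.
\end{lem}

\begin{pf}
If the property fails for $x$ and $I$, then the vector $D=(d(x,y_j))_{j\in I}$ satisfies $QD=0$ for some integer matrix $Q$ with $n+1$ independent rows. Fix $I$ and $Q$.

Consider the open subset of $M\times M^N$ where $0<d(x,y_j)<\iota$ for all $j\in I$. On it, $D$ is a smooth submersion, as one sees by moving the $y_j$. So $\{QD=0\}$ is a submanifold of dimension $nN-1$, and its projection to $M^N$ has measure zero. There are only countably many pairs $(I,Q)$.
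\end{pf}

\section{Proof of the Theorems}

\subsection{Kronecker's theorem}

We use Kronecker's theorem in the following form \cite[Theorem 444]{HW}. If $L_1,\dots,L_k$ are linearly independent over $\Q$, then the line $\lambda\mapsto(\lambda L_1,\dots,\lambda L_k)$ is dense in $(\R/2\pi\mathbb{Z})^k$. Consequently, for $b_i\geq0$,
\begin{equation}\label{kron}
\sup_{\lambda\in\R}\sum_{i=1}^kb_i\cos(\lambda L_i-\theta)=\sum_{i=1}^kb_i .
\end{equation}

\subsection{Localization and the spectral function}

We prove Theorems \ref{loc} and \ref{spec} together. In both, (iii) implies (i) by Proposition \ref{forms}, and (i) implies (ii).

Assume (ii). Take $\delta=\kappa$ for Theorem \ref{loc} and $\delta=0$ for Theorem \ref{spec}. Almost every point is $\delta$-bounded; in the first case this is Lemma \ref{banach}. If $M$ has conjugate points, Proposition \ref{rigid} gives (iii).

Suppose then that $M$ has no conjugate points. We will reach a contradiction. Fix $r$ as in \eqref{time}. At a $\delta$-bounded point $x$, inequality \eqref{key} holds with $m_\gamma=0$ for all $\lambda$, all $T$ and all $y$ with $d(x,y)>r$.

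We first bound the blocks of the sum. In \eqref{key} replace $T$ by $6T$, take $\lambda=\pm1/(6T)$, and put $u_\gamma=L_\gamma/(6T)$. The half-sum and the half-difference of the two expressions give
$$|\cos\theta|\sum_\gamma\beta(u_\gamma)a_\gamma\cos u_\gamma\leq B,\qquad|\sin\theta|\sum_\gamma\beta(u_\gamma)a_\gamma\sin u_\gamma\leq B .$$
All the terms are nonnegative, since $\beta$ is supported in $(-1,1)$. If $T\leq L_\gamma\leq3T$, then $\beta(u_\gamma)=1$, and both $\cos u_\gamma$ and $\sin u_\gamma$ exceed $1/7$. One of $|\cos\theta|$, $|\sin\theta|$ is at least $1/\sqrt2$. Hence
\begin{equation}\label{dyadic}
\sum_{\gamma:\,T\leq L_\gamma\leq3T}a_\gamma\leq10B\qquad\text{for }T>0,\ d(x,y)>r .
\end{equation}
We now examine four cases. In the first three we choose the $\delta$-bounded point $x$ in the set $E$ of Corollary \ref{mass}.

\begin{enumerate}
\item {\bf $\delta=0$.} Since $\kappa>0$, inequality \eqref{dyadic} contradicts \eqref{block} for large $T$. This proves Theorem \ref{spec}.

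\item {\bf $\delta=\kappa$ and $n$ is even.} Summing \eqref{block} over the values $T=3^k$ gives
\begin{equation}\label{infinite}
\int_{d(x,y)>r}\sum_\gamma a_\gamma\,dy=\infty .
\end{equation}
On the other hand $|\cos\theta|=|\cos(n\pi/2)|=1$. Taking $\lambda=0$ in \eqref{key} and letting $T\to\infty$, we get $\sum_\gamma a_\gamma\leq B$ whenever $d(x,y)>r$. This contradicts \eqref{infinite}.

\item {\bf $\delta=\kappa$ and the metric is analytic.} By Lemma \ref{analytic}, formula \eqref{kron} applies to the sum in \eqref{key} for almost every $y$. Letting $T\to\infty$ gives $\sum_\gamma a_\gamma\leq B$ for almost every $y$ with $d(x,y)>r$. Again this contradicts \eqref{infinite}.

\item {\bf $\delta=\kappa$ and the Liouville entropy is positive.} Let $U(v)$ be the unstable Green solution of the Riccati equation, that is, the decreasing limit of $A'_{g^{-t}v}(t)A_{g^{-t}v}(t)^{-1}$ as $t\to\infty$. It is bounded and measurable, and the Liouville entropy equals $\int_{SM}\tr U$ \cite{FM}. By monotonicity,
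$$\partial_t\log J(v,t)\geq\tr U(g^tv).$$
Birkhoff's theorem then gives $\eta>0$, $t_0>0$ and a subset of $SM$ of positive measure on which $J(v,t)\geq e^{\eta t}$ for $t\geq t_0$. Choose a $\kappa$-bounded point $x$ such that this subset meets $S_xM$ in positive measure. By \eqref{area} and \eqref{time}, the left side of \eqref{block} grows exponentially with $T$. This contradicts \eqref{dyadic}.
\end{enumerate}
Theorem \ref{loc} is proved.\hfill\qed

\medskip
In particular localization fails on every smooth closed manifold of nonpositive curvature. There $U\geq0$, so zero entropy forces $U=0$ almost everywhere. The Riccati equation then shows that the metric is flat, hence analytic. In the case left open by Theorem \ref{loc}, the only missing ingredient is the conclusion of Lemma \ref{analytic}.

\subsection{Everywhere divergence}\label{last}

Let $M$ now be as in Theorem \ref{div}, take $\delta=\kappa$, and let $K$ be a compact subset of the interior. If $M$ is closed, we choose $\iota>0$ less than the injectivity radius.

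If $M$ has a boundary, we embed it isometrically in a closed manifold $M'$ of the same dimension. We choose $\iota$ less than the injectivity radius of $M'$ and less than $d(K,\partial M)$, and we apply Lemma \ref{rank} in $M'$. By finite propagation speed, $\cos(tP)(x,\cdot)$ is the same on $M$ and on $M'$ for $x\in K$ and $|t|\leq\iota$. Moreover
$$\psi(\lambda-P)+\psi(\lambda+P)=\frac1\pi\int\hat\psi(t)e^{i\lambda t}\cos(tP)\,dt,$$
and the kernel of $\psi(\lambda+P)$ is $O(\lambda^{-\infty})$. So Lemma \ref{wave} and Proposition \ref{transfer} remain valid on $M$ for $x\in K$ and $T=\iota$. Lemma \ref{compare} is unchanged.

\begin{prop}\label{masses}
For every $H>0$ there is a probability measure $\mu$, with finite support in the interior of $M$, such that
$$\sup_{\lambda>0}|S^\kappa_\lambda\mu(x)|>H\qquad\text{for every }x\in K .$$
\end{prop}

\begin{pf}
Take $T=\iota$ and $0<\epsilon<\iota/2$. For $x\in K$, at most one geodesic contributes to $G$, and
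$$G(\lambda;x,y)=w(x,y)\cos\big(\lambda\,d(x,y)-\theta\big).$$
Here $w\geq0$ is continuous on $K\times M$, and it vanishes unless $0<d(x,y)<\iota$. We have $J(v,t)\geq ct^{n-1}$ for $v$ based in $K$ and $t\leq\iota$. So \eqref{area} gives
$$\frac1{\mathrm{vol}\,M}\int_Mw(x,y)\,dy\geq W:=c'\log\frac{\iota}{2\epsilon},$$
where $c'>0$ does not depend on $x\in K$ or on $\epsilon$.

The functions $w(x,\cdot)$ are equicontinuous. Taking a long initial segment of an equidistributed sequence, we find interior points $y_1,\dots,y_N$ such that
$$\frac1N\sum_{j=1}^Nw(x,y_j)>W-1\quad\text{for all }x\in K,\qquad\frac nN\max w<1 .$$
These conditions are open in $(y_1,\dots,y_N)$. After a small perturbation, the points also satisfy Lemma \ref{rank}. Let $\mu$ be the uniform probability measure on them.

Let $x\in K$ and $I=\{j:w(x,y_j)>0\}$. After removing at most $n$ indices from $I$, the numbers $d(x,y_j)$ are linearly independent over $\Q$. The removed terms have total weight less than $1$. Applying \eqref{kron} to the other terms, we obtain
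$$\sup_{\lambda\in\R}\int G(\lambda;x,y)\,d\mu(y)\geq W-3 .$$
By Proposition \ref{transfer} and Lemma \ref{compare},
$$\sup_{\lambda>0}|S^\kappa_\lambda\mu(x)|\geq\frac{W-3}{C},$$
where $C$ does not depend on $\epsilon$. It remains to take $\epsilon$ small enough.
\end{pf}

We can now prove Theorem \ref{div}. For $H>0$ put
$$\mathcal{O}(K,H)=\Big\{f\in L^1(M):\ \sup_{\lambda>0}|S^\kappa_\lambda f(x)|>H\text{ for all }x\in K\Big\}.$$
If $f$ belongs to this set then, by compactness, finitely many values of $\lambda$ suffice for all $x\in K$. Each $S^\kappa_\lambda$ is bounded from $L^1(M)$ to $C(M)$, so $\mathcal{O}(K,H)$ is open.

Let us show that it is dense. Let $h$ be smooth with compact support in the interior, and let $\eta>0$. The eigenfunction series of $h$ converges absolutely and uniformly, so $C_h=\sup_\lambda\|S^\kappa_\lambda h\|_\infty$ is finite. Proposition \ref{masses} gives $\mu$ such that
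$$\sup_{\lambda>0}|S^\kappa_\lambda\mu|>\frac{H+C_h}{\eta}\qquad\text{on }K .$$
Again finitely many values of $\lambda$ suffice, and the corresponding kernels are continuous. So the inequality persists when $\mu$ is replaced by a smooth probability density $p$ close enough to $\mu$ in the weak topology. Then $h+\eta p$ lies in $\mathcal{O}(K,H)$, at distance $\eta$ from $h$.

Finally, exhaust the interior by compact sets $K_m$. By Baire's theorem, $\bigcap_m\mathcal{O}(K_m,m)$ is a dense $G_\delta$. For each $f$, the means $S^\kappa_\lambda f(x)$ are bounded when $\lambda$ stays bounded. So this intersection is exactly the set of functions described in Theorem \ref{div}.\hfill\qed

\end{document}
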